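\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\hw}{\hat w}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}

\title[Kinetic limit at finite coupling]
{Kinetic limit for the $N$-component Schr\"odinger equation at finite coupling}
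\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study a cubic Schr\"odinger system with $N$ components and Gaussian initial data on a large torus of dimension $d\ge2$, when $N\to\infty$ and the strength of the interaction stays fixed. The potential has zero integral and the initial spectrum satisfies a Penrose condition. We prove that, up to a time proportional to $N$, the spectrum converges to a solution of the large-$N$ wave kinetic equation, in which the interaction is screened by a dielectric function depending on the solution. The proof combines a bound for diagrams in terms of their genus with a stability argument that uses only second moments of the perturbation series.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The setting}
Wave turbulence theory describes the spectrum of a random wave field by a kinetic equation, provided that the nonlinearity is weak \cite{ZLF}. Physicists predict that for a field with a large number $N$ of components this restriction can be dropped. The spectrum should then evolve on times of order $N$, according to a kinetic equation whose coupling depends on the spectrum itself. This \emph{large-$N$}, or \emph{vertex-resummed}, kinetic equation is used to describe non-thermal fixed points of Bose gases and scalar fields \cite{POBB,WBB,CPG} and strong wave turbulence \cite{RS1,RS2}. It was found by a formal summation of Feynman diagrams. Our aim is to derive it from the equations of motion.

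Let $d\ge2$ and $\T=\R^d/L\Z^d$. For $u=(u_1,\dots,u_N):\R\times\T\to\C^N$ we consider the Hamiltonian system
\begin{equation}\label{NLS}
i\partial_tu=-\tfrac12\Delta u+\cN(u,u,u),\qquad
\cN(u,v,z)=N^{-1}\big(w*(u\cdot\bar v)\big)z .
\end{equation}
The potential $w$ is a fixed finite real even measure on $\R^d$. We assume that $\hw(q)=\int e^{-iq\cdot x}w(dx)$ is smooth and that $\hw(0)=0$. Hence
\begin{equation}\label{w}
|\hw(q)|\le C\min(1,|q|^2).
\end{equation}
An example is the nonlinearity $\mathrm{const}\cdot N^{-1}(|u|^2-\varphi*|u|^2)u$, where $\varphi$ is a real even Schwartz function with integral one. This is the vector NLS equation with a local average of the density subtracted.

We write $u_a=L^{-d/2}\sum_{k\in\Lambda}\hat u_a(k)e^{ik\cdot x}$, where $\Lambda=(2\pi/L)\Z^d$, and take
\begin{equation}\label{data}
\hat u_a(0,k)=\sqrt{n_0(k)}\,g_{a,k}.
\end{equation}
Here $n_0\ge0$ is a Schwartz function and $g_{a,k}$ are independent standard complex Gaussian variables. We study the limit
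\begin{equation}\label{lim}
N\to\infty,\qquad L/N\to\infty,\qquad L\le N^\alpha,
\end{equation}
where $\alpha>1$ is arbitrary and fixed.

\subsection{Results}
In integrals over momenta, $dk$ denotes the Lebesgue measure divided by $(2\pi)^d$. Let $\om(k)=|k|^2/2$. For a function $f$ on $\R^d$ and $q\in\R^d$ put
\begin{equation}\label{DF}
E_k=\om(k+q)-\om(k),\quad D_k=f(k)-f(k+q),\quad F_k=f(k)f(k+q).
\end{equation}
The response kernel and the dielectric function of $f$ are
\begin{align}
K_f(q,\theta)&=i\hw(q)\!\int\! e^{-i\theta E_k}D_k\,dk
=2\hw(q)\sin\frac{\theta|q|^2}2\int\! e^{-i\theta q\cdot k}f(k)\,dk,\label{K}\\
\eps_f(q,E)&=1+\int_0^\infty e^{iE\theta}K_f(q,\theta)\,d\theta,\qquad\Im E\ge0.\notag
\end{align}
The large-$N$ kinetic equation is
\begin{equation}\label{KE}
\partial_\tau f=Q_1(f),\qquad f(0)=n_0,
\end{equation}
where the collision operator with coupling constant $\la$ is
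\begin{equation}\label{Q}
Q_\la(f)(k)=2\pi\iint
\frac{\la^2\hw(q)^2\,(F_kD_{k'}-D_kF_{k'})}{\eps_{\la f}(q,E_k)\,\eps_{\la f}(-q,-E_k)}\,
\delta(E_k-E_{k'})\,dk'dq .
\end{equation}
For real $\la f$ the denominator equals $|\eps_{\la f}(q,E_k)|^2$. Without it, \eqref{Q} is a four-wave collision integral of the usual form. Up to normalization, \eqref{KE} is equation (A.3)--(A.5) of \cite{RS1} for system \eqref{NLS}.

We impose the Penrose condition
\begin{equation}\label{Pen}
\eps_{n_0}(q,E)\notin(-\infty,0]\qquad\text{for all }q\in\R^d,\ \Im E\ge0 .
\end{equation}
Equivalently, $\eps_{\la n_0}$ has no zeros for $0\le\la\le1$. This holds if $w$ is small. It also holds \emph{with no restriction on the size of $w$} if $\hw\ge0$ and $n_0$ is a strictly decreasing function of $|k|$; see Appendix~\ref{a:Q}.

Let $\cX$ be the space of $C^2$ functions with finite norm
$\|f\|_\cX=\max_{|\beta|\le2}\sup_k(1+|k|)^{d+1}|\partial^\beta f(k)|$.

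\begin{main}
Assume \eqref{Pen}. There is $\tau_0>0$, depending only on $d$, $w$ and $n_0$, with the following properties.

\emph{(i)} Equation \eqref{KE} has a unique real analytic solution $f:[0,\tau_0]\to\cX$.

\emph{(ii)} For every $K>0$ and all large $N$ there is an event $\Omega_N$ of probability at least $1-N^{-K}$, on which the solution of \eqref{NLS}, \eqref{data} exists in $H^{d+2}$ up to time $\tau_0N$. In the limit \eqref{lim},
\[
\sup_{0\le t\le\tau_0N}\ \sup_{k\in\Lambda,\ a\le N}
\Big|\EE\big(\mathbf 1_{\Omega_N}|\hat u_a(t,k)|^2\big)-f(t/N,k)\Big|\to0 .
\]

\emph{(iii)} If the solution exists up to time $\tau_0N$ almost surely, the indicator may be omitted.
\end{main}

The assumption $\hw(0)=0$ is a real restriction. It excludes the pure contact interaction considered in \cite{WBB,CPG}, for which the problem remains open; we explain its role after Lemma~\ref{l:unif}. We also do not claim that $\tau_0$ is the full lifespan of $f$.

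\subsection{Related work}
For scalar weakly nonlinear Schr\"odinger equations the kinetic limit is well understood. Lukkarinen and Spohn \cite{LuS} treated equilibrium time correlations; see \cite{MNST} for lattice fermions. Out of equilibrium, times shorter than the kinetic one were studied in \cite{BGHS,CG}. Deng and Hani reached the kinetic time in \cite{DH1}, and the whole lifespan of the kinetic solution in \cite{DH2}. In these works the coupling tends to zero, and the collision kernel is given by second order perturbation theory. In \eqref{Q}, all orders contribute to the kernel.

Rigorous results on the dynamics of large-$N$ vector models, such as \cite{SSZZ,LLO}, concern the mean-field limit. For \eqref{NLS} the mean-field equation is the Hartree equation for random fields, whose homogeneous states were studied in \cite{LeS,CdS}. All such states are stationary, so \eqref{KE} describes the first non-trivial evolution of the spectrum.

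The analogue of \eqref{KE} for particles is the Lenard--Balescu equation \cite{Len,Bal}. Duerinckx and Saint-Raymond \cite{DSR} justified the corresponding correction near equilibrium for times $N^r$ with small $r$. For a tagged particle in simplified models, times of order $N$ were reached in \cite{DLB,BLB}. We know of no earlier rigorous derivation of \eqref{KE}, even on time intervals of length $o(N)$.

\subsection{Methods}
As in \cite{CG,DH1}, we construct an approximate solution of high order and then control the equation linearized around it. Since the coupling is not small, we expand in a conformal image of the coupling constant. This is a classical resummation device, and we use the polynomial version from \cite[Section 2.2]{Bar}.

The $U(N)$ symmetry gives a closed hierarchy for moments, whose iteration produces chord diagrams. We show by Weyl differencing that a diagram of genus $g$ is small enough to compensate for the number of such diagrams, which is known from \cite{HZ}. The principle of balancing the number of diagrams against a gain that grows with their complexity comes from \cite{ESY,DH1}.

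The linearized equation needs no diagrams. We differentiate the approximate solution with respect to the initial data, and bound the derivative by Bernstein's inequality for polynomials. This gives an approximate propagator, which we invert using the symplectic form. A similar use of the symplectic form is known in KAM theory \cite{LGJV}.

\subsection{Notation}
We set $\br k=1+|k|$ and $M=\lfloor\log^2N\rfloor$. The number $N$ is always sufficiently large. Constants $C,c>0$ do not depend on $N$, $L$ or the order of an expansion. For $s\ge0$ and a complex function $n$ on $\R^d$,
\[
|n|_s=\max_{|\beta|\le d+1}\sup_k\br k^{s+d+1}|\partial^\beta n(k)| .
\]
Sobolev norms are $\|u\|_\sigma^2=\sum_{a,k}\br k^{2\sigma}|\hat u_a(k)|^2$. The constants in the Sobolev embedding and product inequalities are uniform in $L$ and $N$. Functions of $k$ are identified with Fourier multipliers.

Let $\phi_L(\eta)=\sum_{y\in L\Z^d}\br{\eta-y}^{-d-1}$. The integral of $\phi_L$ along any segment of length $L$ is bounded by a constant. Therefore
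\begin{equation}\label{line}
\int_0^N\phi_L(\eta+tq)\,dt\le C\big(|q|^{-1}+N/L\big).
\end{equation}

\section{Intermediate results and scheme of the proof}

\subsection{The linear response}
For $q\in\Lambda$ let $K^L_n(q,\theta)$ be given by \eqref{K} for $\theta\le N$, with the integral replaced by $L^{-d}$ times the sum over any translate of $\Lambda$. Set it equal to zero for $\theta>N$. Inverses below are taken in the convolution algebra of finite measures on $[0,\infty)$, with the total variation norm.

\begin{lemma}\label{l:resp}
There are a bounded complex neighbourhood $\cU$ of $[0,1]$ and $c_0>0$ such that, uniformly in $\la\in\cU$ and $q$,
\[
\big\|(\delta_0+\la K_f(q,\cdot))^{-1}\big\|+\big\|(\delta_0+\la K^L_n(q,\cdot))^{-1}\big\|\le C
\]
whenever $\|f-n_0\|_\cX\le c_0$ and $|n-n_0|_0\le c_0$.
\end{lemma}

\begin{proof}
By \eqref{K}, $\|K_f(q,\cdot)\|_{L^1}\le C|\hw(q)||q|^{-1}\|f\|_\cX$. The rescaled kernels $|q|^{-1}K_{n_0}(q,\theta/|q|)$ depend continuously on $q\ne0$ in $L^1$. By \eqref{w} they tend to zero as $q\to0$ or $q\to\infty$, so together with $0$ they form a compact set.

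The Paley--Wiener theorem \cite[Chapter 2]{GLS} states that $\delta_0+a$, with $a\in L^1(\R_+)$, is invertible if its Laplace transform has no zeros in the closed right half-plane. By \eqref{Pen} and compactness, the inverses of $\delta_0+\la K_{n_0}$ are bounded uniformly in $q$ and $\la\in[0,1]$. This persists under small perturbations in $L^1$.

It remains to note that $\|K_n^L-K_n\|_{L^1(0,N)}\le C|n|_0N/L$. Indeed, by Poisson summation the difference is at most $C|n|_0\sum_{y\in L\Z^d\setminus0}\br{\theta q-y}^{-d-1}$. This sum is $O(L^{-d-1})$ if $N|q|\le L/2$, and otherwise we use \eqref{line}.
\end{proof}

\subsection{Approximate solutions}
Fix $r>1$ and a real polynomial $\psi(\zeta)=\sum_j\psi_j\zeta^j$ such that
\[
\psi(0)=0,\qquad\psi(1)=1,\qquad\psi(\{|\zeta|\le r^2\})\subset\cU .
\]
To find them, note that $\log(1-\vartheta\zeta)/\log(1-\vartheta)$ maps the closed unit disc into $\cU$ if $\vartheta<1$ is close to $1$. Take a Taylor polynomial of high degree and divide it by its value at $1$.

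Put a factor $\la$ in front of $\cN$ in \eqref{NLS}, and let $u(\la)$ be the solution in formal powers of $\la$. Write $u(\psi(\zeta))=\sum_\mu\zeta^\mu U_\mu$. Then $U_0$ is the free evolution of the data $u_0=u(0)$, and for $\mu\ge1$
\begin{equation}\label{Umu}
(i\partial_t+\tfrac12\Delta)U_\mu=\sum_{j+\mu_1+\mu_2+\mu_3=\mu}\psi_j\,\cN(U_{\mu_1},U_{\mu_2},U_{\mu_3}),\qquad U_\mu(0)=0 .
\end{equation}
Thus $U_\mu$ is a polynomial of degree at most $2\mu+1$ in $(u_0,\bar u_0)$. Our approximate solution is $U=\sum_{\mu\le M}U_\mu$.

For data \eqref{data} with a spectrum $n$ in place of $n_0$, let
\[
G_{\mu_1\mu_2}(t,k;n)=\EE\,\hat U_{\mu_1,a}(t,k)\,\overline{\hat U_{\mu_2,a}(t,k)} .
\]
This does not depend on $a$. Formula \eqref{amp} below extends it to all $k\in\R^d$ and to complex $n$, as a polynomial in $n$ satisfying
\begin{equation}\label{shift}
G_{\mu_1\mu_2}(t,k+k';n)=G_{\mu_1\mu_2}\big(t,k;n(\cdot+k')\big).
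\end{equation}
The main estimate of the paper is the following.

\begin{proposition}\label{p:bound}
For every $s>0$ there is $\tau_s\in(0,1]$ such that
\[
|G_{\mu_1\mu_2}(t,k;n)|\le C_s\,r^{-\mu_1-\mu_2}\br k^{-s}
\]
for $0\le t\le\tau_sN$, $k\in\R^d$, $\mu_1+\mu_2\le2M$ and $|n-n_0|_s\le c_0$.
\end{proposition}

Given this bound, it suffices to pass to the limit in each order separately.

\begin{proposition}\label{p:limit}
For every fixed $\mu$, uniformly in $\tau\in[0,1]$ and $k\in\R^d$,
\[
\sum_{\mu_1+\mu_2=\mu}G_{\mu_1\mu_2}(N\tau,k;n_0)\to f_\mu(\tau,k).
\]
Here $f_\mu$ is a polynomial in $\tau$ of degree at most $\mu$ with Schwartz coefficients. The formal series $\sum\zeta^\mu f_\mu$ solves $\partial_\tau f=Q_{\psi(\zeta)}(f)$, $f(0)=n_0$.
\end{proposition}

\subsection{Approximation of the exact solution}
Let $\tau_*=\min(\tau_{d+1},\tau_{5d+5})$. The next result is deduced from Proposition~\ref{p:bound} alone.

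\begin{theorem}\label{t:exact}
For every $K>0$ there is an event $\Omega_N$ of probability at least $1-N^{-K}$, on which the solution of \eqref{NLS}, \eqref{data} exists up to time $\tau_*N$ and
\[
\sup_{0\le t\le\tau_*N}\|u(t)-U(t)\|_{d+2}\le e^{-c\log^2N}.
\]
\end{theorem}

\subsubsection*{Plan of the remaining sections}
Proposition~\ref{p:bound} is proved in Section~\ref{s:est}. Section~\ref{s:proofs} contains the proofs of Proposition~\ref{p:limit}, Theorem~\ref{t:exact} and the Main Theorem. Appendix~\ref{a:Q} concerns the collision operator, and Appendix~\ref{a:energy} gives an energy inequality.

\section{Estimates}\label{s:est}

\subsection{The moment hierarchy and its diagrams}
Let $\la_1,\la_2$ be formal real variables. We regard $v_a=e^{it\om}(u_a(\la_1),u_a(\la_2))$ as a vector in $L^2(\T)\otimes\C^2$ and put $P_a=|v_a\rangle\langle v_a|$. Let $e_q=e^{it\om}e^{iq\cdot x}e^{-it\om}$. For $\iota=(q,l)\in\Lambda\times\{1,2\}$ set $E_\iota=e_q\otimes|l\rangle\langle l|$ and $c_\iota=\la_lL^{-d}\hw(q)$. Then
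\[
i\partial_tP_a=\frac1N\sum_{b=1}^N\sum_\iota c_\iota\tr(E_\iota^*P_b)\,[E_\iota,P_a].
\]
Identities are understood coefficientwise in $\la_1,\la_2$. In this derivation we assume $n\ge0$ and $|n|_{d+1}<\infty$. Then all Fourier series converge absolutely, and the sums of absolute values have finite moments.

Let $F$ be a multilinear form, $B$ an operator and $l\le p<N$. We claim that
\begin{equation}\label{Ward}
\begin{split}
\EE F(P_1,\dots,P_p)\tr(BP_l)={}&\EE F(P_1,\dots,P_p)\tr(BP_{p+1})\\
&+\EE F(P_1,\dots,P_lBP_{p+1},\dots,P_p).
\end{split}
\end{equation}
Indeed, the law of $v$ is $U(N)$-invariant. So the derivation $v_l\,\partial/\partial v_{p+1}-\bar v_{p+1}\,\partial/\partial\bar v_l$, which belongs to the complexified Lie algebra, maps polynomials to polynomials with zero expectation. Applying it to $F(P_1,\dots,P_p)\langle v_l|B|v_{p+1}\rangle$ gives \eqref{Ward}. Since the components are exchangeable, we obtain
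\begin{equation}\label{hier}
\begin{split}
i\partial_t\EE F(P_1,\dots,P_p)=\sum_{j\le p}\sum_\iota c_\iota\,\EE\Big\{&F(\dots,[E_\iota,P_j],\dots)\tr(E_\iota^*P_{p+1})\\
&+\frac1N\sum_{l\le p}F^{jl}_\iota\Big\}.
\end{split}
\end{equation}
Here $F^{jl}_\iota$ is obtained by first replacing $P_l$ with $P_lE_\iota^*P_{p+1}$, and then replacing the $j$-th argument $A$ with $[E_\iota,A]$. The case $j=l$ is included.

We iterate \eqref{hier}, starting from $F(P)=\langle k,1|P|k,2\rangle$, and expand the commutators. At time zero the $P_a$ are independent, and $\EE P_a$ is $n$ times the $2\times2$ matrix with all entries $1$. We leave the factor $\C^2$ aside for a moment and put $\Pi(A)=L^{-d}\sum_q\hw(q)\tr(e_q^*A)e_q$. Each term is then an expression described by a rooted tree. Its leaves are copies of $n$, and its nodes are of three kinds:
\begin{itemize}
\item \emph{potential} nodes $\Pi(A)B$ or $B\,\Pi(A)$, with \emph{emitter} $A$ and \emph{absorber} $B$;
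\item \emph{product} nodes $Ae_q^*B$;
\item \emph{kick} nodes $e_qA$ or $Ae_q$.
\end{itemize}
Product nodes are matched bijectively with kick nodes. A matched pair, called an \emph{exchange}, has a common time and a common $q$, and carries the weight $N^{-1}L^{-d}\hw(q)$.

A \emph{vertex} is a potential node or an exchange. Each vertex $e$ has a time $t_e\in[0,t]$. Times strictly increase from child to parent, except that a kick node may be the parent of its own partner. A \emph{diagram} $D$ is a tree with a matching for which this set of times $\mathcal T_D(t)$ is non-empty. Terms of the iteration correspond bijectively to diagrams together with an ordering of their times. We write $m$ for the number of vertices and $\ell$ for the number of exchanges. There are $m+1$ leaves, and at most $C^m$ possible trees. The letter $h$ will index potential nodes, and $c$ will index exchanges.

In the Fourier basis,
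\[
\langle k|\Pi(A)|k'\rangle=\hw(k'-k)\,L^{-d}\sum_{p\in\Lambda}\langle k|e_p^*Ae_p|k'\rangle .
\]
So a diagram can be written as a word in the letters $n,e,e^*$, to which every vertex contributes two letters. We join them by a \emph{chord}. To compute a matrix element we assign a momentum to each gap of the word, including its two ends. Reading from the left, the momentum jumps by some $p_e\in\Lambda$ at the first end of the chord $e$, and by $-p_e$ at the second. The momentum of a gap, and the momentum $k_j$ of a leaf $j$, is therefore $k$ plus the sum of $p_e$ over the chords covering it.

Define the antisymmetric \emph{crossing matrix} $\Gamma$ as follows. We put $\Gamma_{ee'}=1$ if $e'$ begins inside $e$ and ends after it, and $\Gamma_{ee'}=0$ if the two chords do not cross. A letter with momenta $k'$ on its left and $k''$ on its right has the phase $t_e(\om(k')-\om(k''))$. Hence the two letters of $e$ contribute $t_ep_e\cdot(\Gamma p)_e$. The \emph{amplitude} of $D$ is
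\begin{equation}\label{amp}
A_D(t,k)=\frac{\pm i^m}{N^\ell}\int_{\mathcal T_D(t)}L^{-dm}\sum_{p\in\Lambda^m}
e^{i\Phi}\prod_e\hw(q_e)\prod_jn(k_j)\prod_edt_e,
\end{equation}
where
\[
\Phi=\sum_{e<e'}\Gamma_{ee'}(t_e-t_{e'})\,p_e\cdot p_{e'},\qquad q_c=p_c,\qquad q_h=(\Gamma p)_h .
\]
Potential chords do not cross each other, so $q_h$ depends only on the exchange momenta $p_c$.

Now build the word in the order of increasing time. We start with the two gaps adjacent to each leaf. Each vertex uses up three free gaps and creates a new one, whose momentum is a signed sum of theirs. This has two consequences.

First, the four gaps of a vertex have the same index in $\C^2$, while leaves impose no condition on these indices. So all the indices are determined by those at the ends of the word. Thus each diagram carries a single monomial $\la^D$ of degree $m$ in $\la_1,\la_2$, and up to terms of degree $N$
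\begin{equation}\label{series}
\EE\,\hat u_a(t,k;\la_1)\overline{\hat u_a(t,k;\la_2)}=\sum_D\la^DA_D(t,k).
\end{equation}

Second, the momentum of every gap has the form
\begin{equation}\label{legs}
\textstyle\sum_ja_jk_j,\qquad a_j\in\{0,\pm1,\pm2\}.
\end{equation}
In particular the leaf momenta determine $(k,p)$, and $\br k\le2\prod_j\br{k_j}$. For fixed $k$, one of the leaf momenta is determined by the other $m$. Hence
\begin{equation}\label{sum}
L^{-dm}\sum_{p\in\Lambda^m}\prod_j\br{k_j}^{-s-d-1}\le C_s^{m+1}\br k^{-s}.
\end{equation}

\subsection{A bound for an arbitrary diagram}
We need slightly more general amplitudes. We allow different functions $n_j$ at the leaves. We also allow a \emph{delay} at each potential node $h$. This means that the potential acting at time $t_h$ is computed from the density of the emitter at time $s_h=t_h-\theta_h$, and that $\hw(q_h)$ is replaced by integration against a measure $\cW_h(q_h;d\theta_h)$ on $[0,\infty)$ with $\cW_h(0)=0$. Formula \eqref{amp} is the case $\cW_h=\hw\,\delta_0$.

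\begin{lemma}\label{l:unif}
For $0\le t\le N$,
\[
|A_D(t,k)|\le C_s^{m+1}\Big(\frac tN\Big)^\ell\br k^{-s}\prod_j|n_j|_s\,
\prod_h\sup_{q\ne0}\big(1+|q|^{-1}\big)\|\cW_h(q)\| .
\]
The same bound holds when the sums over momenta are replaced by integrals.
\end{lemma}

\begin{proof}
The \emph{loop} of $h$ is the part of the word for which $h$ is the innermost covering potential chord. Every loop contains a leaf. The part not covered by any potential chord is the root loop.

Fix the exchange momenta, the exchange times and the delays. Instead of $p_h$ use the variables $\ka_h=k+\sum_{h'}p_{h'}$, where $h'$ runs over $h$ and the potential chords covering it. Each momentum in the loop of $h$ is $\ka_h$ plus a fixed vector.

The phase is a sum of terms $(\text{time})\cdot(\om(k')-\om(k''))$ with $k',k''$ in the same loop. There is one term for each exchange letter, one for each emission and one for each absorption. So the phase is affine in the variables $\ka_h$. Its gradient in $\ka_h$ is $s_hq_h+\xi_h$, where $\xi_h$ depends only on the fixed variables and on the times of potential chords inside $h$.

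Apply Poisson summation in each $\ka_h$ and integrate by parts $d+1$ times. This bounds the sum over all $\ka_h$ by
\[
C_s^{m+1}\prod_j|n_j|_s\prod_h\phi_L(s_hq_h+\xi_h)
\]
times the same sum with the summand $\prod_j\br{k_j}^{-s-d-1}$. Next integrate over the $s_h$, starting with the outermost chords, and use \eqref{line}. The exchange times give $t^\ell$, the delays give the norms of $\cW_h$, and \eqref{sum} completes the proof.
\end{proof}

The factor $|q|^{-1}$ is the lifetime of a density fluctuation with wave vector $q$. We assume $\hw(0)=0$ in order to compensate for it.

\subsection{Diagrams of high genus}
Attach to a disc one untwisted band for each exchange chord. The \emph{genus} $g$ of $D$ is the genus of this surface. The restriction of $\Gamma$ to the exchanges is the intersection form of the surface, so it has rank $2g$.

By \cite{HZ}, the number $a_g(\ell)$ of pairings of $2\ell$ points with genus $g$ satisfies
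\[
(\ell+1)a_g(\ell)=(4\ell-2)a_g(\ell-1)+(2\ell-1)(\ell-1)(2\ell-3)a_{g-1}(\ell-2).
\]
By induction $a_g(\ell)\le4^\ell\ell^{3g}$. Therefore, for $m\ge1$,
\begin{equation}\label{count}
\#\{\text{diagrams with $m$ vertices and genus $g$}\}\le C^mm^{3g}.
\end{equation}

\begin{lemma}\label{l:genus}
Let $|n-n_0|_s\le c_0$, $0\le t\le N$, $g\ge1$ and $0<\gamma\le1$. Then the amplitude \eqref{amp} satisfies
\[
|A_D(t,k)|\le\br k^{-s}\Big(C_s^m\gamma^{g/8}+(m/\gamma)^{C_sm}N^{-g/8}\Big).
\]
\end{lemma}

\begin{proof}
We use one direction in $\R^d$ to integrate over the potential times, and another to gain from the crossings. Since $m\ge2$, constants can be absorbed in powers of $m$. Fix a smooth even $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

\emph{Step 1. Small transfers.}
At each potential node split $\hw$ into the low part $\hw(q)\chi(|q|/\gamma)$ and the remaining high part. By \eqref{w} and Lemma~\ref{l:unif}, each low part gives a factor $C\gamma$. So the terms with at least $g/8$ low nodes give the first summand. Fix a term with fewer than $g/8$ low nodes.

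\emph{Step 2. Factorization.}
Let $\varrho=\gamma m^{-C_1}$ with a large constant $C_1$. By a smooth partition of unity write $n=\sum_{y\in\varrho\Z^d}n_y$, with $n_y$ supported in the ball of radius $C\varrho$ around $y$. Each $n_y$ is the Fourier transform of a measure of total variation at most $C\br y^{-s-d-1}$. The function $\hw$ and its two parts are Fourier transforms of measures of total variation at most $C$.

Choose a piece $n_{y_j}$ at each leaf, and a point $p^0$ where the resulting summand in \eqref{amp} does not vanish. By \eqref{legs}, $|p_e-p_e^0|\le\varrho':=Cm\varrho$ on the support of this summand. Also by \eqref{legs}, the sum of $\prod_j\br{y_j}^{-s-d-1}$ over the choices for which $p^0$ exists is at most $(m/\gamma)^{Cm}\br k^{-s}$.

Consider the vectors $(1,j,\dots,j^{d-1})$ with $1\le j\le dm$. Any $d$ of them form a matrix whose inverse has norm at most $m^C$. So for any $q$, at most $d-1$ of them have scalar product with $q$ smaller in modulus than $m^{-C'}|q|$. Thus one of them, $b_1$, satisfies $|b_1\cdot q_h^0|\ge\gamma m^{-C'}$ for all high nodes $h$. Complete it to an orthogonal system of integer vectors $b_1,\dots,b_d$ of lengths at most $m^C$.

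Let $x_e^i$ be the component of $p_e-p_e^0$ along $b_i/|b_i|$. We may insert the cutoff $\prod_{e,i}\chi(x_e^i/\varrho')$ without changing the sum. If $C_1$ is large, then $\varrho'\le1/4$, and on the support of the cutoff the first component of $q_h$ satisfies
\begin{equation}\label{trans}
|q_h^1|\ge\gamma m^{-C}\qquad\text{for all high nodes }h .
\end{equation}

The lattice $\Lambda$ is a union of at most $m^C$ cosets of $(2\pi/L)\sum_i\Z b_i$. Fix a coset for each $p_e$. Then $x^i_e$ runs over an arithmetic progression with step $a_i=2\pi|b_i|/L$. Finally, write all the factors $n_{y_j}$ and all the potential factors as integrals of characters. For fixed characters the sum over $p$ equals, up to a factor of modulus one, $S_1\cdots S_d$, where
\[
S_i=L^{-m}\sum_{x^i}\prod_e\chi(x^i_e/\varrho')\,
\exp\Big(i\sum_{e<e'}\Gamma_{ee'}(t_e-t_{e'})p^i_ep^i_{e'}+i\beta^i\cdot x^i\Big).
\]
The vectors $\beta^i$ do not depend on the times, and $|S_i|\le C^m$. It remains to prove that
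\begin{equation}\label{S12}
N^{-\ell}\int_{[0,N]^m}|S_1||S_2|\prod_edt_e\le(m/\gamma)^{Cm}N^{-g/8}.
\end{equation}

Let $\Theta_i(\eta)$ be the supremum of $|L^{-1}\sum_x\chi(x/\varrho')e^{ix\eta}|$ over all progressions with step $a_i$. This function is bounded by $C$ and has period $L/|b_i|$. By Poisson summation its integral over a period is at most $C$. Since $N\le L$,
\begin{equation}\label{Theta}
\int_0^N\Theta_i(\eta+tz)\,dt\le m^C\big(1+\min(N,|z|^{-1})\big).
\end{equation}

\emph{Step 3. The first direction.}
In $S_1$ sum first over the variables $x_h^1$. The phase is affine in them. The coefficient of $x_h^1$ is $t_hq_h^1$ plus a term independent of the potential times. By \eqref{trans} and \eqref{Theta}, for any values of the exchange times,
\begin{equation}\label{S1}
\int|S_1|\prod_hdt_h\le(m/\gamma)^{Cm}N^{g/8}.
\end{equation}

\emph{Step 4. The second direction.}
There is a set $I$ of $2g$ exchanges such that $\Gamma_{II}$ is non-singular. Its Pfaffian equals $2^{-g}\sum_{|A|=g}\pm\det\Gamma_{A,I\setminus A}$. Hence there are disjoint sets $A,B$, of $g$ exchanges each, with $\det\Gamma_{AB}\ne0$.

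In $S_2$ fix all variables except $x_A$ and $x_B$. These two groups are coupled only by the phase $\sum_{c\in A,c'\in B}\Gamma_{cc'}(t_c-t_{c'})x_cx_{c'}$. Apply the Cauchy--Schwarz inequality in $x_A$, expand the square of the sum over $x_B$, and then sum over $x_A$. We get
\[
|S_2|^2\le\Xi:=C^mL^{-g}\sum_{y\in(a_2\Z\cap[-1,1])^B}\ \prod_{c\in A}
\Theta_2\Big(t_c(\Gamma_{AB}y)_c-\sum_{c'\in B}\Gamma_{cc'}t_{c'}y_{c'}\Big).
\]
The function $\Xi$ depends only on exchange times, and each $t_c$ with $c\in A$ occurs in one factor only. The map $y\mapsto\Gamma_{AB}y$ is injective, with values in $(a_2\Z\cap[-m,m])^A$. So by \eqref{Theta} the average of $\Xi$ over the exchange times is at most
\[
C^m\Big(\frac{m^C}{NL}\sum_{z\in a_2\Z,\ |z|\le m}\big(1+\min(N,|z|^{-1})\big)\Big)^g\le m^{Cm}N^{-g/2}.
\]
Thus the average of $\Xi^{1/2}$ is at most $m^{Cm}N^{-g/4}$. Together with \eqref{S1} this gives \eqref{S12}.
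\end{proof}

\subsection{Proof of Proposition~\ref{p:bound}}
The function $G_{\mu_1\mu_2}$ is the coefficient of $\zeta_1^{\mu_1}\zeta_2^{\mu_2}$ in \eqref{series} with $\la_l=\psi(\zeta_l)$. Only diagrams with $m\le\mu:=\mu_1+\mu_2$ contribute. For bounded $\mu$ the claim follows from Lemma~\ref{l:unif}. So let $\mu$ be large, and put $g_0=\mu/\log^2\mu$.

\emph{Diagrams with $g>g_0$.} Each of them enters with a coefficient of modulus at most $C^\mu$. Use \eqref{count} and Lemma~\ref{l:genus} with $\gamma=\exp(-\log^3\mu)$. Since $g\le\mu$, the total contribution is at most $\br k^{-s}$ times
\[
\exp\Big(C\mu-\frac{\mu\log\mu}{10}\Big)+\exp\Big(C\mu\log^3\mu-\frac{\mu\log N}{8\log^2\mu}\Big).
\]
This is less than $r^{-\mu}$, because $\mu\le2M$ implies $\log^5\mu=o(\log N)$.

\emph{Diagrams with $g\le g_0$.} Call a potential node a \emph{bubble} if its absorber is a leaf and it is itself the emitter of a potential node. Call a diagram \emph{reduced} if it has no bubbles. Every diagram is obtained in a unique way from a reduced one, by inserting chains of bubbles between potential nodes and their emitters. This does not change the genus. A bubble carries the same coupling $\la_l$ as its parent.

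The two orders of the factors in a bubble form a commutator with $n$. By the first formula in \eqref{K}, inserting a bubble therefore convolves the potential in time with $-\la_lK_n^L(q,\cdot)$. Hence the sum over all insertions into a reduced diagram $D$ is the Taylor series of $\la^D$ times the amplitude with the delays
\[
\cW_h(q)=\hw(q)\big(\delta_0+\la_{l(h)}K_n^L(q,\cdot)\big)^{-1}.
\]
By Lemmas~\ref{l:resp} and \ref{l:unif} and by \eqref{w}, this function is analytic in $\cU^2$ and bounded there by $C_s^{m+1}\tau_s^\ell\br k^{-s}$.

A reduced diagram with a non-zero amplitude has $m\le5\ell$. To see this, consider the forest formed by the non-root loops under nesting. Take a loop with no exchange letters. If it has no children, then $q_h=0$ and the amplitude vanishes. If it has exactly one child, the diagram contains a bubble. So at most $2\ell$ loops contain exchange letters, and all the others have at least two children. Hence there are at most $4\ell$ potential nodes.

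By \eqref{count}, the sum of these analytic functions over the reduced diagrams with $m\le\mu$ and $g\le g_0$ is bounded by
\[
(g_0+1)\mu^{3g_0}\sum_mC_s^{m+1}\tau_s^{m/5}\br k^{-s}\le C_s'e^{4\mu/\log\mu}\br k^{-s}
\]
if $\tau_s$ is small. Cauchy's inequality on the polydisc $|\zeta_l|\le r^2$ gives a further factor $r^{-2\mu}$. This proves the proposition.\qed

\section{Proofs of the limit theorems}\label{s:proofs}

\subsection{Proof of Proposition~\ref{p:limit}}
Put $\la_1=\la_2=\la$ and $n=n_0$. We compute the limit of $A_D(N\tau,k)$ for a fixed diagram $D$. The argument allows $\tau$ and $k$ to vary along convergent sequences. Together with the decay in Lemma~\ref{l:unif}, this makes the convergence uniform.

\emph{Step 1. Integrals instead of sums.}
Cutting $n_0$ off outside a large ball changes both \eqref{amp} and its continuous analogue by a uniformly small amount, by Lemma~\ref{l:unif}. On a compact set the derivatives of $\Phi$ are $O(N)=o(L)$. So by Poisson summation and non-stationary phase, the sum and the integral with the cutoff differ by $O(L^{-j})$ for every $j$. We may therefore replace the sum in \eqref{amp} by an integral.

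\emph{Step 2. Localization of the potential times.}
Write $t_c=N\sigma_c$. Then
\[
\Phi=N\sum_{c,c'}\sigma_c\Gamma_{cc'}\,p_c\cdot p_{c'}+\sum_hp_h\cdot\eta_h,\qquad
\eta_h=\sum_c\Gamma_{hc}(t_h-N\sigma_c)p_c .
\]
By \eqref{legs}, $\prod_jn_0(k_j)$ is a Schwartz function of $(k,p)$. Integration over the $p_h$ turns it into a Schwartz function $I$ of $k$, $(p_c)$ and $(\eta_h)$. By \eqref{w},
\[
\int|\hw(q_h)|\br{\eta_h}^{-3}dt_h\le
C\Big\langle N\operatorname{dist}\Big(\sum_c\Gamma_{hc}\sigma_cp_c,\ \R q_h\Big)\Big\rangle^{-1}.
\]
If $h$ is crossed by two or more exchanges, the distance is positive for almost all $(\sigma,p)$, because $d\ge2$. Then $A_D\to0$ by dominated convergence. If $h$ is not crossed at all, then $q_h=0$ and $A_D=0$.

So assume that each $h$ is crossed by exactly one exchange $c(h)$. We say that $h$ \emph{belongs} to $c(h)$, and that the two nodes of an exchange belong to it. Write $t_h=N\sigma_{c(h)}+\theta_h$, so that $\eta_h=\theta_hq_h$. The function $I\prod_e\hw(q_e)$ is now independent of $N$ and $\sigma$. Each of its Schwartz seminorms in $k$ is integrable in $(p_c)$ and $(\theta_h)$.

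The indicator of $\mathcal T_D(N\tau)$ converges almost everywhere. In the limit $0<\sigma_c<\tau$, nodes belonging to different exchanges are ordered by $\sigma$, and nodes belonging to the same exchange are ordered by $\theta$, with $\theta=0$ for the exchange itself.

If two exchanges cross, the Riemann--Lebesgue lemma in $\sigma$, applied for almost every $(p,\theta)$, gives $A_D\to0$. Otherwise $A_D$ converges to $\tau^\ell$ times a Schwartz function of $k$.

\emph{Step 3. The surviving diagrams.}
Suppose that the limit is not zero. By the ordering of times, if a node and one of its ancestors belong to $c$, then so do all nodes between them.

Let $v$ be the lowest common ancestor of the two nodes of $c$. It is not the product node of another exchange $c'$. Indeed, the kick of $c'$ would lie outside the subtree of $v$, so $c$ and $c'$ would cross. Two cases remain.

(a) The node $v$ is the kick of $c$, and is the parent of its partner. No potential node belongs to $c$.

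(b) The node $v$ is a potential node. Its emitter contains exactly one node of $c$, so $v$ belongs to $c$. The nodes belonging to $c$ are exactly those on the two paths from $v$ down to the nodes of $c$. The intermediate nodes are potential nodes, and the paths pass through their emitters.

In both cases we call the set of nodes belonging to $c$ a \emph{collision}. Collisions are connected and partition the nodes of the tree. Hence the subtrees attached below a collision are themselves diagrams, and their chords cross no outside chords. In the limit each of them acts as a Fourier multiplier, equal to its own limiting amplitude at time $\sigma_c$.

\emph{Step 4. Summation.}
Let $f(\tau)=\sum_D\la^m\lim A_D(N\tau,\cdot)$, as a formal series in $\la$. Decomposing diagrams at the top collision, we find
\[
f(\tau)=n_0+\int_0^\tau\mathcal C_\la(f(\sigma))\,d\sigma .
\]
Here $\mathcal C_\la(f)$ is the sum of all collisions, with $f$ in place of each attached subtree.

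Case (a) contributes a multiple of $\int\hw(q)[e_q,fe_q^*f]\,dq$, which vanishes because $\hw$ is even. In case (b) the two paths start from $-i[e_q,f]$ and $fe_q^*f$. Summing over their lengths gives the Duhamel series of the Hartree equation linearized at $f$. Write its two solutions, in the original representation, as $\sum x_k|k+q\rangle\langle k|$ and $\sum y_k|k\rangle\langle k+q|$. With the notation \eqref{DF}, $b=\la\hw(q)$ and $[x]=\int x_k\,dk$, they satisfy
\begin{equation}\label{xy}
\begin{aligned}
i\partial_\theta x_k&=E_kx_k+b[x]D_k,& x_k(0)&=-iD_k,\\
-i\partial_\theta y_k&=E_ky_k+b[y]D_k,& y_k(0)&=F_k .
\end{aligned}
\end{equation}
At the node $v$ either solution may be the emitter. Computing the two commutators gives
\begin{equation}\label{coll}
\begin{gathered}
\mathcal C_\la(f)(k)=\int b^2\big(J(k+q,-q)-J(k,q)\big)\,dq,\\
J(k,q)=-i\int_0^\infty\big([x]y_k-[y]x_k\big)\,d\theta .
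\end{gathered}
\end{equation}
In Appendix~\ref{a:Q} we show that this equals $Q_\la(f)$ for Schwartz $f$ and small $\la$. So the two operators have the same Taylor coefficients. Substituting $\la=\psi(\zeta)$ completes the proof.\qed

\subsection{Proof of Theorem~\ref{t:exact}}
Let $T=\tau_*N$ and $r_1=\sqrt r$. Denote by $U_\mu'$ the real derivative of $U_\mu$ with respect to $u_0$, and set
\[
\mathfrak a(t)=\sum_{\mu\le M}r_1^\mu\|U_\mu(t)\|_{2d+2},\qquad
\mathfrak b(t)=\sum_{\mu\le M}r_1^\mu\|U_\mu'(t)\|_{H^{d+1}\to L^2}.
\]

\emph{Step 1. The approximate solution.}
Proposition~\ref{p:bound} with $s=5d+5$ gives $\EE\|U_\mu(t)\|_{2d+2}^2\le N^Cr^{-2\mu}$. We use Gaussian hypercontractivity \cite[Chapter 5]{Jan}: for $p\ge2$, the $L^p$ norm of a Gaussian polynomial of degree $j$ is at most $(p-1)^{j/2}$ times its $L^2$ norm. By Minkowski's inequality this also holds for polynomials with values in a Hilbert space. Fix $p>2$ with $p-1<r_1$. Then $\EE\,\mathfrak a(t)^p\le N^C$.

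By \eqref{Umu}, $\partial_t\mathfrak a\le C\mathfrak a^3$, and so $\partial_t\mathfrak a^{p-2}\le C\mathfrak a^p$. Therefore
\begin{equation}\label{a}
\EE\sup_{t\le T}\mathfrak a(t)^{p-2}\le N^C .
\end{equation}

\emph{Step 2. Its derivative.}
Let $\nu(k)=c(1+|k|^2)^{-d-1}$, with $c$ so small that $|\nu|_{d+1}\le c_0$. Let $v_0$ be Gaussian data with spectrum $\nu$, independent of $u_0$. For $-1\le\vartheta\le1$ the data $u_0+\vartheta v_0$ have the spectrum $n_0+\vartheta^2\nu$. Proposition~\ref{p:bound} with $s=d+1$ gives
\[
\EE\|U_\mu(t;u_0+\vartheta v_0)\|_0^2\le N^Cr^{-2\mu}.
\]
The expression under the norm is a polynomial in $\vartheta$ of degree at most $2\mu+1$. By Bernstein's inequality, the derivative at $0$ of a polynomial with values in a Hilbert space is bounded by its degree times its supremum on $[-1,1]$. Thus
\[
\EE\|U_\mu'(t)v_0\|_0^2\le N^Cr^{-2\mu}.
\]
The Cameron--Martin space of $v_0$ is $H^{d+1}$. So the expectation over $v_0$ is comparable to the squared Hilbert--Schmidt norm of $U_\mu'(t):H^{d+1}\to L^2$, which dominates the squared operator norm. Hence $\EE\,\mathfrak b(t)\le N^C$.

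Differentiating \eqref{Umu} gives $\mathfrak b(t)\le1+C\int_0^t\mathfrak a^2\mathfrak b$. By \eqref{a} and Markov's inequality, the event
\[
\Omega_N=\Big\{\sup_{t\le T}\big(\mathfrak a(t)+\mathfrak b(t)\big)\le N^{C_K}\Big\}
\]
has probability at least $1-N^{-K}$ if $C_K$ is large. From now on we work on $\Omega_N$, and constants may depend on $K$.

Let $R=(i\partial_t+\frac12\Delta)U-\cN(U,U,U)$. Since $\psi(1)=1$, the function $-R$ is the sum of $\psi_j\cN(U_{\mu_1},U_{\mu_2},U_{\mu_3})$ over $\mu_i\le M$ with $j+\mu_1+\mu_2+\mu_3>M$. Consequently
\begin{equation}\label{R}
\|R(t)\|_{2d+2}+\|R'(t)\|_{H^{d+1}\to L^2}\le N^Cr_1^{-M}.
\end{equation}

\emph{Step 3. The linearized equation.}
Let $S(t,t')$ be the real linear propagator of
\begin{equation}\label{lin}
i\partial_tz=\cH z:=-\tfrac12\Delta z+N^{-1}(w*|U|^2)z+2N^{-1}\big(w*\Re(\bar U\cdot z)\big)U .
\end{equation}
The operator $\cH$ is symmetric with respect to $\Re\langle\cdot,\cdot\rangle$. Hence $S$ preserves the symplectic form $\Im\langle\cdot,\cdot\rangle$. We claim that
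\begin{equation}\label{S}
\|S(t,t')\|_{H^{d+2}\to H^{d+2}}\le N^C,\qquad t,t'\in[0,T].
\end{equation}

Let $T'\le T$ be the largest time such that $\|S(t,t')\|_{L^2\to L^2}\le r_1^{M/2}$ for all $t,t'\le T'$. The derivative $U'$ solves \eqref{lin} with the source $R'$, and $U'(0)$ is the identity. So Duhamel's formula and \eqref{R} give
\[
\|S(t,0)\|_{H^{d+1}\to L^2}\le N^C,\qquad t\le T'.
\]
Let $z$ solve \eqref{lin}. Using this bound and the identity $\Im\langle z(0),\varphi\rangle=\Im\langle z(t'),S(t',0)\varphi\rangle$, we get for $t,t'\le T'$
\[
\|z(t)\|_0\le N^C\|z(0)\|_{d+1},\qquad\|z(0)\|_{-d-1}\le N^C\|z(t')\|_0 .
\]
Put $Z=\sup_{t\le T'}\|z(t)\|_{d+2}$ and $\vartheta=1/(2d+3)$. By inequality \eqref{energy} of Appendix~\ref{a:energy} and interpolation,
\[
Z\le C\|z(t')\|_{d+2}+N^C\|z(0)\|_{d+1}\le C\|z(t')\|_{d+2}+N^CZ^{1-\vartheta}\|z(t')\|_0^\vartheta .
\]
This proves \eqref{S} for $t,t'\le T'$. By symplectic duality the same bound holds in $H^{-d-2}$, and by interpolation it holds in $L^2$. The norm of $S$ in $L^2$ is continuous in $t,t'$, since $\cH+\frac12\Delta$ is bounded. As $N^C=o(r_1^{M/2})$, we conclude that $T'=T$.

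\emph{Step 4. The nonlinear equation.}
Equation \eqref{NLS} is locally well posed in $H^{d+2}$. Let $y(t)=\sup_{t'\le t}\|u(t')-U(t')\|_{d+2}$. As long as $u$ exists and $t\le T$, estimates \eqref{R} and \eqref{S} give
\[
y\le N^C\big(r_1^{-M}+y^2+y^3\big).
\]
Since $y(0)=0$, by continuity $y\le2N^Cr_1^{-M}$. So the solution extends to time $T$ and obeys the required bound.\qed

\subsection{Proof of the Main Theorem}
(i) Apply Proposition~\ref{p:bound} with $s=d+1$. By \eqref{shift}, derivatives of $G_{\mu_1\mu_2}$ in $k$ are expressed through its derivatives in $n$, in the directions $\partial^\beta n_0$. The proposition holds in a complex ball around $n_0$, so Cauchy's inequality bounds these derivatives. Passing to the limit we obtain
\[
\|f_\mu(\tau)\|_\cX\le C(\mu+1)r^{-\mu},\qquad0\le\tau\le\tau_* .
\]
Thus $f(\tau;\zeta)=\sum_\mu\zeta^\mu f_\mu(\tau)$ converges in $\cX$ uniformly for $|\zeta|\le r_1$ and $\tau\le\tau_*$, and equals $n_0$ at $\tau=0$. Choose $\tau_0\le\tau_*$ so that $\|f(\tau;\zeta)-n_0\|_\cX<c_0$ for these $\zeta$ and for $\tau\le\tau_0$. By Appendix~\ref{a:Q}, both sides of
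\[
f(\tau;\zeta)=n_0+\int_0^\tau Q_{\psi(\zeta)}\big(f(\sigma;\zeta)\big)\,d\sigma
\]
are analytic in $|\zeta|<r_1$ with values in $L^1$. By Proposition~\ref{p:limit} they have the same Taylor series. Hence $f=f(\cdot\,;1)$ solves \eqref{KE}.

A polynomial of degree $\mu$ that is bounded by $1$ on an interval is bounded by $r_1^\mu$ in a fixed complex neighbourhood of it, namely a Bernstein ellipse. So $f$ is analytic in $\tau$. An analytic solution is unique, since the equation determines its Taylor coefficients at $\tau=0$.

(ii) By Propositions~\ref{p:bound} and \ref{p:limit},
\[
\EE|\hat U_a(t,k)|^2-f(t/N,k)\to0
\]
uniformly in $t\le\tau_0N$ and $k$. With the exponent $p>2$ chosen above, hypercontractivity gives $\EE|\hat U_a(t,k)|^p\le C$. Hence the complement of $\Omega_N$ contributes $o(1)$ to the second moment. On $\Omega_N$ we may replace $U$ by $u$, by Theorem~\ref{t:exact}.

(iii) Conservation of mass gives $|\hat u_a(t,k)|^2\le\|u_0\|_0^2$. So the complement of $\Omega_N$ contributes at most $CNL^dN^{-K/2}$, which tends to zero if $K$ is large.\qed

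\appendix

\section{The collision operator}\label{a:Q}

\subsection*{Analyticity}
Let $\la\in\cU$ and $\|f-n_0\|_\cX<c_0$. The function $1/\eps_{\la f}$ is the Laplace transform of the first inverse in Lemma~\ref{l:resp}. So it is bounded, and depends analytically on $(\la,f)$ in the supremum norm. Since $E_k-E_{k'}=q\cdot(k-k')$,
\[
\int\delta(E_k-E_{k'})|D_{k'}|\,dk'\le C|q|^{-1}\|f\|_\cX .
\]
Also $\iint|F_k|\,dk\,dq\le C\|f\|_\cX^2$, and $\hw(q)^2/|q|$ is bounded. This bounds the $L^1$ norm of the term with $F_kD_{k'}$ in \eqref{Q}, and the other term is symmetric. Hence $(\la,f)\mapsto Q_\la(f)$ is analytic with values in $L^1$.

\subsection*{Computation of the collision sum}
We follow the Laplace transform method used for the Lenard--Balescu equation \cite{Len,Bal}. Fix a Schwartz function $f$, a small $\la$ and $q\ne0$. In \eqref{xy} the functions $[x]$ and $[y]$ are integrable, while $x_k$ and $y_k$ are bounded. Insert $e^{-2\gamma\theta}$ into the integral defining $J$. Below, $i0$ stands for $i\gamma$, and $\gamma\downarrow0$ at the end. Put
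\[
\chi_\pm(E)=\int\frac{D_k\,dk}{E_k-E\mp i0},\qquad
\varphi_\pm(E)=\int\frac{F_k\,dk}{E_k-E\mp i0},\qquad\eps_\pm=1+b\chi_\pm .
\]
Then $\eps_\pm(E)=\eps_{\la f}(\pm q,\pm E)$. By \eqref{xy}, the transforms $\tilde x=\int_0^\infty e^{iE\theta}x\,d\theta$ and $\tilde y=\int_0^\infty e^{-iE\theta}y\,d\theta$ are
\begin{align*}
\tilde x_k&=\frac{D_k}{\eps_+(E)\,(E-E_k+i0)},&[\tilde x]&=-\frac{\chi_+}{\eps_+},\\
\tilde y_k&=\frac{i\,(F_k-bD_k\varphi_-/\eps_-)}{E_k-E+i0},&[\tilde y]&=\frac{i\varphi_-}{\eps_-}.
\end{align*}
Parseval's identity and the relation $b\chi_+=\eps_+-1$ give
\begin{align*}
J(k,q)=\int_\R\frac{dE}{2\pi}\Big\{&\frac{F_k\,\chi_+/\eps_+}{E-E_k-i0}+\frac{D_k\,\varphi_-/\eps_-}{E_k-E+i0}\\
&-\frac{D_k\varphi_-}{\eps_+\eps_-}\Big(\frac1{E_k-E+i0}+\frac1{E-E_k+i0}\Big)\Big\}.
\end{align*}
The first term is computed by a residue in the upper half-plane. The second is analytic in the lower half-plane and is $O(|E|^{-2})$, so its integral vanishes. The bracket in the third tends to $-2\pi i\,\delta(E-E_k)$. Therefore
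\[
J(k,q)=i\,\frac{F_k\chi_+\eps_-+D_k\varphi_-}{\eps_+\eps_-}\bigg|_{E=E_k}.
\]
Under $(k,q)\mapsto(k+q,-q)$ the quantities $D_k,F_k,\chi_\pm,\varphi_-$ turn into $-D_k,F_k,\chi_\mp,-\varphi_+$. So
\[
J(k+q,-q)-J(k,q)=i\,\frac{D_k(\varphi_+-\varphi_-)-F_k(\chi_+-\chi_-)}{\eps_+\eps_-}.
\]
Now $\chi_+-\chi_-=2\pi i\int D_{k'}\,\delta(E_{k'}-E_k)\,dk'$, and the same formula holds for $\varphi_\pm$ with $F$ in place of $D$. Thus \eqref{coll} coincides with \eqref{Q}.

\subsection*{The Penrose condition}
The following criterion is standard, cf.\ \cite{LeS}. Let $\hw(q)>0$, and let $n_0$ be a strictly decreasing function of $|k|$. Then $D_k$ has the same sign as $E_k$. For real $E\ne0$,
\[
\Im\eps_{n_0}(q,E)=\pi\hw(q)\int D_k\,\delta(E_k-E)\,dk\ne0 .
\]
For $\Im E>0$ or $E=0$, the symmetry $k\mapsto-k-q$ gives
\[
\eps_{n_0}(q,E)=1+\hw(q)\int\frac{D_kE_k}{E_k^2-E^2}\,dk .
\]
This is non-real if $E^2$ is non-real, and is at least $1$ if $E^2\le0$. If $\hw(q)=0$, then $\eps_{n_0}=1$. So \eqref{Pen} holds when $\hw\ge0$.

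\section{An energy inequality}\label{a:energy}

Let $\sigma=d+2$ and $T'\le N$. Assume that $\|U\|_{2d+2}+\|\partial_tU\|_{2d}\le N^C$ on $[0,T']$, as is the case on $\Omega_N$. We show that every $H^\sigma$ solution of \eqref{lin} satisfies, for $t'\le T'$,
\begin{equation}\label{energy}
\sup_{t\le T'}\|z(t)\|_\sigma\le C\|z(t')\|_\sigma+N^C\sup_{t\le T'}\|z(t)\|_0 .
\end{equation}

In this proof $O(\cdot)$ hides factors $N^C$. Let $y=\partial^\beta z$ with $|\beta|\le\sigma$, and let $h=\bar U\cdot y$. By the Leibniz rule, $i\partial_ty=\cH y+O(\|z\|_{\sigma-1})$ in $L^2$. The complex linear part of $\cH$ is self-adjoint, so
\[
\frac d{dt}\|y\|_0^2=-\frac2N\Im\int h\,(w*h)\,dx+O\big(\|z\|_\sigma\|z\|_{\sigma-1}\big).
\]
The first term on the right is a time derivative up to lower order terms. Indeed, $\|h\|_{-1}=O(\|z\|_{\sigma-1})$, and $i\partial_th=-\frac12\Delta h+O(\|z\|_\sigma)$ in $H^{-1}$. Hence the quantity $I=\int h\,(1-\Delta)^{-1}(w*h)\,dx$ satisfies
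\[
I=O\big(\|z\|_{\sigma-1}^2\big),\qquad
i\,\frac{dI}{dt}=\int h\,(w*h)\,dx+O\big(\|z\|_\sigma\|z\|_{\sigma-1}\big).
\]
Integrating in time and summing over $\beta$, we get
\[
\sup\|z\|_\sigma^2\le C\|z(t')\|_\sigma^2+N^C\sup\|z\|_\sigma\,\sup\|z\|_{\sigma-1}.
\]
Now \eqref{energy} follows from $\|z\|_{\sigma-1}\le\|z\|_\sigma^{1-1/\sigma}\|z\|_0^{1/\sigma}$ and Young's inequality.\qed

\end{document}
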